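\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{tikz}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand\R{{\mathbb R}}
\newcommand\CB{{\mathcal B}}
\newcommand\CN{{\mathcal N}}
\newcommand\la{\lambda}
\newcommand\si{\sigma}
\newcommand\vt{\vartheta}
\newcommand\lea{\lessapprox}

\begin{document}

\title[The bilinear Bochner-Riesz operator in the plane]
{Sharp estimates for the planar bilinear Bochner-Riesz operator with non-Banach exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the critical index for $L^p\times L^q\to L^r$ boundedness of the bilinear Bochner-Riesz operator on $\R^2$ for all $1\le p,q\le 2$, and for all $r\le 1$ with $\min\{p,q\}\le 4/3$. In particular, the necessary condition given by the decay of the kernel is sharp for $p,q\le 4/3$, which is a bilinear form of the Carleson-Sj\"olin theorem, and the critical index on $L^1\times L^\infty$ is $2/3$. The proof combines $L^4$ orthogonality with an analysis of fold singularities of the phase.
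\end{abstract}

\maketitle

\section{Introduction and main theorem}

Let $\alpha\ge0$. The bilinear Bochner-Riesz operator of order $\alpha$ on $\R^d$ is
\[
\CB^\alpha(f,g)(x)=\iint e^{2\pi i x\cdot(\xi+\eta)}\big(1-|\xi|^2-|\eta|^2\big)_+^\alpha\,\widehat f(\xi)\widehat g(\eta)\,d\xi d\eta .
\]
It governs the spherical summability of a product of two Fourier integrals. The bilinear Bochner-Riesz problem, formulated by Bernicot, Grafakos, Song and Yan \cite{BGSY}, asks for the infimum of those $\alpha$ for which
\begin{equation}\label{pqr}
\|\CB^\alpha(f,g)\|_{r}\lesssim \|f\|_{p}\|g\|_{q},\qquad \frac1r=\frac1p+\frac1q .
\end{equation}
We call this infimum the critical index. In this paper $d=2$, the dimension in which the linear problem was solved by Carleson and Sj\"olin \cite{CS}.

Much of the work on \eqref{pqr} concerns $p,q\ge2$. Jeong, Lee and Vargas \cite{JLV} dominated $\CB^\alpha$ by products of square functions. Jeong and Lee \cite{JL} adapted this method to the maximal operator, and their result was improved by Jotsaroop and Shrivastava \cite{JS}. Square functions are much less effective below $L^2$. For $r\le1$ the sufficient conditions known to us are
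\[
\alpha>\tfrac2r-2\quad (p,q\le 2),\qquad \alpha>\tfrac2p-1\quad(p\le2\le q),
\]
and those obtained by interpolating them with the trivial bound for $\alpha>\frac32$ (see \cite{BGSY,LW,HLZ}). In the other direction, the size of the kernel forces $\alpha\ge \frac2r-\frac52$ \cite{BGSY}. For $r\le1$ these results identify the critical index only at $(p,q)=(1,1)$ and $(2,2)$. The weak type endpoint at the first of these points is the subject of recent work of Choudhary and Shrivastava \cite{ChS}.

To state our result we set
\[
\gamma(s)=\begin{cases}\frac2s-\frac54,& 1\le s\le \frac43,\\[2pt]
\frac1s-\frac12,&\frac43\le s\le 2,\\[2pt]
\frac1{2s}-\frac14,&2\le s\le\infty,\end{cases}
\qquad
\alpha(p,q)=\max\Big\{\gamma(p)+\gamma(q),\ \frac5{3p}-1\Big\}\quad (p\le q).
\]
By symmetry there is no loss in assuming $p\le q$.

\begin{theorem}\label{thm:main}
Let $d=2$, $1\le p\le q\le\infty$ and $\frac1r=\frac1p+\frac1q\ge1$. Suppose that $q\le 2$ or $p\le\frac43$. Then \eqref{pqr} holds if $\alpha>\alpha(p,q)$ and fails if $\alpha<\alpha(p,q)$.
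\end{theorem}

\begin{figure}[ht]
\begin{tikzpicture}[scale=4.4]
\fill[gray!30] (1,0)--(1,1)--(0,1)--(.25,.75)--(.5,.75)--(.5,.5)--(.75,.5)--(.75,.25)--cycle;
\draw (0,0) rectangle (1,1);
\draw[dashed] (0,1)--(1,0);
\draw (.75,.25)--(.75,1) (.25,.75)--(1,.75) (.5,1)--(.5,.5)--(1,.5);
\draw (.75,.5)--(1,.3333) (.5,.75)--(.3333,1);
\foreach \x/\y in {1/1,1/.75,1/.5,1/.3333,1/0,.75/.75,.75/.5,.75/.25,.5/.5}
  \fill (\x,\y) circle (.01);
\node[right] at (1,1) {$\frac32$}; \node[right] at (1,.75) {$1$};
\node[right] at (1,.5) {$\frac34$}; \node[right] at (1,.3333) {$\frac23$};
\node[right] at (1,0) {$\frac23$}; \node[above left] at (.75,.75) {$\frac12$};
\node[above left] at (.75,.5) {$\frac14$}; \node[below left] at (.75,.25) {$\frac14$};
\node[below left] at (.5,.5) {$0$};
\node[below] at (.5,0) {$1/p$}; \node[left] at (0,.5) {$1/q$};
\end{tikzpicture}
\caption{The range of Theorem \ref{thm:main} and its reflection. The critical index is affine on each gray polygon. Its values at the vertices are shown.}
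\label{fig}
\end{figure}

The theorem covers seven eighths of the triangle $r\le1$ (see Figure \ref{fig}). We single out three cases.
\begin{itemize}
\item[(a)] For $p,q\le\frac43$ the critical index is $\frac2r-\frac52$. Thus the kernel condition is sharp on this whole square, as it is for $p\le\frac43$ in the Carleson-Sj\"olin theorem.
\item[(b)] For $\frac43\le p,q\le2$ the critical index is $\frac1r-1$.
\item[(c)] The critical index for $L^1\times L^\infty\to L^1$ is $\frac23$, whereas the linear one on $L^1(\R^2)$ is $\frac12$.
\end{itemize}
The necessary condition holds on a larger range.

\begin{prop}\label{prop:nec}
Let $d=2$, $1\le p\le2$ and $p\le q\le\infty$. If \eqref{pqr} holds, then $\alpha\ge\alpha(p,q)$.
\end{prop}

We do not determine the critical index in the remaining triangle $\frac43<p<2<q\le p'$. There our proof gives \eqref{pqr} for $\alpha>\frac1p-\frac12$, which is half of the previous bound. Nor do we consider the endpoint $\alpha=\alpha(p,q)$.

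The kernel of $\CB^\alpha$ oscillates with the phase
\[
\Phi(x,y,z)=\big(|x-y|^2+|x-z|^2\big)^{1/2}.
\]
For fixed $y$, the mixed Hessian $\Phi_{xz}$ is singular exactly when the triangle $xyz$ has a right angle at $y$. This is a fold, and it degenerates further as $z$ or $x$ approaches $y$. The fold is responsible for the condition $\alpha\ge\frac5{3p}-1$, and the main task is to show that it causes no additional loss at $p=\frac43$. Our key observation is that near the fold the frequency of $g$ determines the direction of $x-y$. Consequently, a wave packet of $g$ interacts with $f$ only along thin strips. We use the geometry of these strips to bound the adjoint operator in $L^4$.

Several classical ideas enter the proof. The $L^4$ orthogonality is due to Fefferman \cite{F} and C\'ordoba \cite{Co}, and the angular Whitney decomposition is that of Tao, Vargas and Vega \cite{TVV}. Decomposing according to the size of the mixed Hessian is a standard way to treat folds (see Phong and Stein \cite{PS} and the survey \cite{GS}). One of our examples uses the thin rectangle of Tao's counterexample \cite{T} for the maximal Bochner-Riesz operator, which He \cite{He} carried over to the bilinear maximal operator.

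In Section 2 we reduce Theorem \ref{thm:main} to estimates with $p=1$ and $p=\frac43$. The former are proved in Section 3, and the latter in Sections 4 and 5. Section 6 contains the proof of Proposition \ref{prop:nec}.

Throughout, $\la$ is large and $\varepsilon>0$ is arbitrarily small. We write $u\lea v$ for $u\le C_\varepsilon\la^{C\varepsilon}v$. From now on the Fourier transform is taken with the kernel $e^{-ix\cdot\xi}$, and the \emph{spectrum} of a function is the support of its Fourier transform. A function is \emph{adapted} to a box if it has uniformly bounded derivatives of every order after the box is rescaled to the unit cube. An error is \emph{negligible} if it is $O(\la^{-N})$, for every $N$, times the norms of the inputs. We omit negligible errors from our inequalities.

\section{Proof of Theorem \ref{thm:main}}

By dilation, for each $\la>0$ the estimate \eqref{pqr} is equivalent to the same estimate, with a constant independent of $\la$, for the operator with kernel
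\begin{equation}\label{kernel}
\la^4k\big(\la\Phi(x,y,z)\big),\qquad k(s)=s^{-2-\alpha}\mathcal J_{2+\alpha}(s).
\end{equation}
Here $\mathcal J$ is the Bessel function. For $s\ge1$ we have $k(s)=\sum_\pm e^{\pm is}k_\pm(s)$, where $k_\pm$ are symbols of order $-\frac52-\alpha$ and $s^{5/2+\alpha}k_\pm(s)$ have nonzero limits as $s\to\infty$. Let
\[
T(f,g)(x)=\iint e^{i\la\Phi(x,y,z)}\varphi(\Phi)f(y)g(z)\,dydz,
\]
where $\varphi$ belongs to a bounded subset of $C_c^\infty([\frac12,2])$. We decompose $k$ dyadically and rescale. Since $\|\cdot\|_r^r$ is subadditive, the sufficiency part of the theorem follows from
\begin{equation}\label{goal}
\|T(f,g)\|_r\lea \la^{\alpha(p,q)-\frac32}\|f\|_p\|g\|_q .
\end{equation}

We shall use the following remark. If a bilinear kernel is supported where $|y-z|\lesssim\si$, then it suffices to prove its $L^p\times L^q\to L^r$ bound for $f,g$ supported in one disc of radius $O(\si)$. Indeed, one sums the $r$-th powers of the local estimates by H\"older's inequality. In particular, the part of $k$ with $s\lesssim1$ gives a bounded operator.

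We first recall the case $p=q=2$, which is in \cite{BGSY}. By Fourier inversion in the variable $\Phi^2$,
\begin{equation}\label{schr}
T(f,g)=\int c(\tau)\,S_\tau f\,S_\tau g\,d\tau,\qquad S_\tau f(x)=\int e^{i\tau|x-y|^2}f(y)\,dy .
\end{equation}
By stationary phase, $|c(\tau)|\lesssim\la^{-1/2}$ and the contribution of $\tau\not\sim\la$ is negligible. Since $\|S_\tau f\|_2=\pi|\tau|^{-1}\|f\|_2$, we get
\begin{equation}\label{22}
\|T(f,g)\|_1\lesssim\la^{-3/2}\|f\|_2\|g\|_2 .
\end{equation}
The new estimates are the following.

\begin{prop}\label{prop:one}
We have
\[
\|T(f,g)\|_1\lea\la^{-3/4}\|f\|_1\|g\|_2,\qquad \|T(f,g)\|_1\lea\la^{-5/6}\|f\|_1\|g\|_3 .
\]
\end{prop}

\begin{prop}\label{prop:43}
Let $\frac1r=\frac34+\frac1q$. Then
\begin{align}
\|T(f,g)\|_r&\lea\la^{-1}\|f\|_{4/3}\|g\|_{q},\qquad q=\tfrac43,\label{V1}\\
\|T(f,g)\|_r&\lea\la^{-5/4}\|f\|_{4/3}\|g\|_{q},\qquad q=2,4.\label{V2}
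\end{align}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:one}, localization and H\"older's inequality give \eqref{goal} for $p=1$ and $q=2,3,\infty$. Frequencies of $f$ larger than $C\la$ contribute negligibly to $T$. So \eqref{V1}, localization and Bernstein's inequality give \eqref{goal} for $(p,q)=(1,\frac43)$. With \eqref{22}, Proposition \ref{prop:43} and symmetry, we now have \eqref{goal} at every vertex in Figure \ref{fig}. On each gray polygon $\alpha(p,q)$ is affine in $(\frac1p,\frac1q)$. Hence \eqref{goal} follows from the bilinear Riesz-Thorin theorem, which remains valid for target exponents $r<1$ (see \cite{GM}). The necessity part is Proposition \ref{prop:nec}.
\end{proof}

\section{$L^2$-estimate for an oscillatory integral operator}

Set $\kappa=\la^{-1/2+\varepsilon}$. We fix a partition of unity on $\R$ by even functions $\beta_J$, $J=\kappa,2\kappa,4\kappa,\dots$. The function $\beta_J$ is supported in and adapted to $[-2J,2J]$, and it vanishes on $[-J/2,J/2]$ unless $J=\kappa$.

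We shall often use the following fact, which we call \emph{frequency localization}. Let $\kappa\le J\lesssim1$, and let $\chi(x,y,z)$ be supported where $\Phi\sim1$ and satisfy $|\partial^\mu\chi|\lesssim_\mu J^{-|\mu|}$. Then, for any fixed $c>0$, the Fourier transform of $e^{i\la\Phi}\chi$ in $y$ is $O((\la+|\xi|)^{-N})$ outside the $c\la J$-neighborhood of $\la\nabla_y\Phi(\operatorname{supp}\chi)$. Indeed, each integration by parts gains at least $(\la J^2)^{-1}\le\la^{-2\varepsilon}$. The same holds in $x$ and in $z$.

Let $U_J$ be the operator with kernel $e^{i\la\Phi}\varphi(\Phi)\beta_J(x\cdot z)$, where in this section
\[
\Phi^2=\Phi(x,0,z)^2=2|x|^2-2x\cdot z+|z|^2 .
\]

\begin{lemma}\label{lem:L2}
We have $\|U_Jg\|_2\lea\la^{-1}J^{-1/2}\|g\|_2$ and $\|U_Jg\|_1\lea\la^{-5/6}\|g\|_3$.
\end{lemma}

Since $T(\delta_0,g)=\sum_JU_Jg$, Proposition \ref{prop:one} follows from the lemma, translation invariance and Minkowski's inequality.

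\begin{proof}
On the support, $\max\{|x|,|z|\}\sim1$. Using smooth radial cutoffs we split $U_J$ into $O(\log\la)$ operators $U$. For each of them either
\[
|x|\sim1,\ \ |z|\lesssim\si=J^{1/2},\qquad\text{or}\qquad |x|\sim1,\ \ |z|\sim\si\gg J^{1/2},
\]
or one of these holds with $x$ and $z$ exchanged. We claim that
\begin{equation}\label{U}
\|U\|_{2\to2}\lea\min\big\{\la^{-1}J^{-1/2},\ \la^{-1/2}J\si^{-1}\big\}.
\end{equation}
The right side is at most $\la^{-5/6}\si^{-1/3}$. When we pass to the $L^3\to L^1$ norm, H\"older's inequality gains $\si^{1/3}$ if $|z|\lesssim\si$, and $\si$ if $|x|\lesssim\si$. So \eqref{U} implies the lemma. The map $(x,z)\mapsto(z/\sqrt2,\sqrt2x)$ preserves $\Phi$ and $x\cdot z$, so in proving \eqref{U} we may assume $|x|\sim1$.

\emph{Reduction to a sector.} Split $x$ smoothly into sectors of angle $cJ/\si$. If $x$ is in the sector with direction $e$, then $|z\cdot e|\lesssim J$. When $|z|\sim\si$, these sets of $z$ overlap boundedly. When $\si=J^{1/2}$, we have $\nabla_z\Phi=-e/\sqrt2+O(\si)$, so the relevant frequencies of $g$ overlap boundedly. Thus it suffices to treat one sector, and we may assume
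\[
x_1\sim1,\qquad |x_2|\lesssim\epsilon\si,\qquad |z_1|\lesssim\epsilon\si^2,\qquad |z_2|\lesssim\si,\qquad\text{where }\epsilon=J/\si^2 .
\]

\emph{Reduction to a cell.} Split $x_1$ smoothly into intervals of length $\epsilon$, and $z_2$ into intervals of length $\epsilon\si$, indexed by $i$ and $j$ respectively. If $\epsilon=1$ there are $O(1)$ cells. Otherwise $|z_2|\sim\si$. With $\varrho=z_2^2/(2x_1^2+z_2^2)$ we have
\[
|\nabla_x\Phi|^2=2-\varrho+O(J),\qquad |\nabla_z\Phi|^2=\tfrac12(1+\varrho)+O(J).
\]
Moreover $|\partial_{x_1}\varrho|\sim\si^2$ and $|\partial_{z_2}\varrho|\sim\si$. Hence, on the cell $(i,j)$, the input and output frequencies are localized to annuli of width $O(\la J)$. These annuli overlap boundedly when one of $i,j$ is fixed and the other varies. By Plancherel's theorem and the Cauchy-Schwarz inequality it suffices to treat one cell. We subdivide it into $O(1)$ cubes of side $c\epsilon$ in the variables
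\begin{equation}\label{var}
(x_1,\ x_2/\si,\ z_1/\si^2,\ z_2/\si).
\end{equation}

\emph{Estimate on a cell.} Put $\zeta=(2x-z)/\Phi$ and $\eta=(x-z)/\Phi$. Then
\begin{equation}\label{hess}
\Phi_{xz}=-\Phi^{-1}(I-\zeta\otimes\eta),\qquad 1-\zeta\cdot\eta=\frac{x\cdot z}{\Phi^2},\qquad\det\Phi_{xz}=\frac{x\cdot z}{\Phi^4}.
\end{equation}
The second bound in \eqref{U} is needed only for $J\lesssim\la^{-1/3}$, since otherwise it follows from the first. For such $J$ we have $|\Phi_{x_2z_2}|=\Phi^{-3}(2x_1^2+O(J))\sim1$. The usual $U^*U$ argument gives the bound $\la^{-1/2}$ in the variables $(x_2,z_2)$. The Cauchy-Schwarz inequality in $(x_1,z_1)$ gives the further factor $(\epsilon\cdot\epsilon\si^2)^{1/2}=J/\si$. This proves the second bound, which implies the first when $J=\kappa$.

Now let $J>\kappa$ and $D=\operatorname{diag}(\si,1)$. By \eqref{hess}, $\Phi_{xz}=DHD$, where $H$ is a uniformly smooth matrix function of the variables \eqref{var} and $|\det H|\sim\epsilon$. Let $H_0$ be its value at a point of the support. Then $\|H_0^{-1}\|\lesssim\epsilon^{-1}$ and $H=H_0+O(c\epsilon)$ on the cell. Substitute $x=(\epsilon u_1,\epsilon\si u_2)$. The $u$-derivatives of $H$ are $O(\epsilon)$. So, if $c$ is small, the $u$-gradient of $\Phi(x,0,z)-\Phi(x,0,z')$ has size $\epsilon\si|H_0D(z-z')|$, and its higher derivatives are bounded by constant multiples of this quantity. Integration by parts bounds the kernel of $U^*U$ by
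\[
C\epsilon^2\si\big(1+\la\epsilon\si|H_0D(z-z')|\big)^{-3}.
\]
The integral of this function is $O(\la^{-2}\epsilon^{-1}\si^{-2})=O(\la^{-2}J^{-1})$, which proves \eqref{U}.
\end{proof}

\section{Decomposition and local estimates}

We write $a=x-y$, $b=x-z$ and $w=z-y=a-b$. We decompose $T$ into $O(\log^3\la)$ pieces with amplitudes
\begin{equation}\label{amp}
\varphi(\Phi)\,\beta_A(|a|)\,\beta_J(a\cdot w)\,\widetilde\beta(b\cdot w).
\end{equation}
Here either $\widetilde\beta=\beta_{\si^2}$ with $\si^2\ge J$ (\emph{type I}), or $\widetilde\beta=\sum_{J'<J}\beta_{J'}$ and $\si^2=J$ (\emph{type II}). When $y$ and $z$ are exchanged, the sum of all pieces of type II becomes a sum of pieces of type I. So only type I has to be considered for \eqref{V1}.

The pieces with $A=\kappa$ are easy. Each of them has $L^1\times L^1\to L^1$ norm $O(\kappa^2)\lea\la^{-1}$. By Lemma \ref{lem:L2} and the Cauchy-Schwarz inequality, their sum has $L^1\times L^2\to L^1$ norm $\lea\kappa\cdot\la^{-3/4}\lea\la^{-5/4}$. After localization these bounds imply \eqref{V1} and \eqref{V2} for this part of $T$.

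From now on we fix a nonzero piece with $A>\kappa$. On its support
\[
|w|^2=a\cdot w-b\cdot w\lesssim\si^2,\qquad |a|^2-|b|^2=a\cdot w+b\cdot w=O(\si^2),
\]
and $|w|\sim\si$ if $J\ll\si^2$. Fix a small constant $c_0$. If $\si<c_0$, then $A\sim1$. In all cases $J\lesssim A\si^2$. We set
\[
\psi=\frac J{A\si}\lesssim\si .
\]

Using a smooth partition of unity in $a/|a|$ at the scale $c\psi$, we write the piece as $\sum_eT_e$, where $e$ runs over equally spaced unit vectors. We may assume that all $e$ lie in an arc of length $\frac1{10}$. In the coordinates given by $e,e^\perp$, the amplitude of $T_e$ is supported in and adapted to the box
\begin{equation}\label{box}
|a_1|\lesssim A,\qquad |a_2|\lesssim J/\si,\qquad |w_1|\lesssim J/A,\qquad |w_2|\lesssim\si .
\end{equation}
Here the bound for $w_1$ follows from $a_1\sim A$ and $a\cdot w=O(J)$. All four sides are $\gtrsim J$, so frequency localization applies.

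If $\si<c_0$, we group the vectors $e$ into consecutive arcs $\Theta$ of length $\si$. Otherwise we use a single arc $\Theta$. Let $e_\Theta$ be the center of $\Theta$, and put
\[
T_\Theta=\sum_{e\in\Theta}T_e,\qquad \vt(\Theta,\Theta')=\si+|e_\Theta-e_{\Theta'}| .
\]
Note that
\begin{equation}\label{schur}
\sum_{\Theta'}\vt(\Theta,\Theta')^{-1}\lea\si^{-1}.
\end{equation}
Let $R_\Theta$ be the rectangle centered at $\la e_\Theta/\sqrt2$ with sides $C\la\si^2$ along $e_\Theta$ and $C\la\si$ along $e_\Theta^\perp$. Since $\nabla_y\Phi=-a/\Phi$ and $\nabla_z\Phi=-b/\Phi$, only the frequencies of $f$ and $g$ in $R_\Theta$ contribute to $T_\Theta(f,g)$. Let $P_\Theta$ be a multiplier operator whose symbol equals $1$ on $R_\Theta$ and is supported in and adapted to its double.

We shall use local $L^2$ averages at the scale $\rho=(\la\si^2)^{-1}\le\la^{-2\varepsilon}J$. Choose a Schwartz function $\phi$ with spectrum in the unit disc and $|\phi(y)|\ge1$ for $|y|\le2$. Set
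\[
MG(y)=\rho^{-2}\int\Big|\phi\Big(\frac{y'-y}\rho\Big)G(y')\Big|^2dy',\qquad
\|G\|_{(s)}=\rho^{\frac2s-1}\Big(\sum_B\|G\|_{L^2(B)}^s\Big)^{1/s},
\]
where $B$ runs over a grid of squares of side $\rho$. Then $\|G\|_{(4)}^2\sim\|MG\|_2$, and the norm $\|\cdot\|_{(4/3)}$ is dual to $\|\cdot\|_{(4)}$.

\begin{lemma}\label{lem:L4}
If each $G_\Theta$ has spectrum in the double of $R_\Theta$, then
\begin{align}
\Big\|\sum_\Theta G_\Theta\Big\|_4^4&\lesssim\sum_{\Theta,\Theta'}\int|G_\Theta G_{\Theta'}|^2,\label{cf}\\
\int|G_\Theta G_{\Theta'}|^2&\lesssim\vt(\Theta,\Theta')^{-1}\int MG_\Theta\,MG_{\Theta'}.\label{bil}
\end{align}
Moreover,
\begin{equation}\label{restr}
\Big(\sum_\Theta\|P_\Theta g\|_{(4/3)}^{4/3}\Big)^{3/4}\lea\si^{-1/4}\|g\|_{4/3}.
\end{equation}
\end{lemma}

\begin{proof}
The inequality \eqref{cf} follows from the bounded overlap of the pairwise sums of the rectangles \cite{F,Co}. Write $\vt=\vt(\Theta,\Theta')$. Translates of the two rectangles, even after enlargement by $\rho^{-1}$, meet in a set of measure $O(\rho^{-2}\vt^{-1})$. With $\phi_y=\phi((\cdot-y)/\rho)$, Plancherel's theorem and the Cauchy-Schwarz inequality therefore give
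\[
\rho^{-2}\|\phi_yG_\Theta\cdot\phi_yG_{\Theta'}\|_2^2\lesssim\vt^{-1}MG_\Theta(y)\,MG_{\Theta'}(y).
\]
Integration in $y$ yields \eqref{bil}. The kernels of the $P_\Theta$ are bounded in $L^1$, so $\|P_\Theta G\|_{(4)}\lesssim\|G\|_{(4)}$. Thus \eqref{schur}, \eqref{cf} and \eqref{bil} show that $\|\sum P_\Theta G_\Theta\|_4^4\lea\si^{-1}\sum\|G_\Theta\|_{(4)}^4$ for arbitrary $G_\Theta$. This is the dual of \eqref{restr}.
\end{proof}

The next lemma says that the frequency of $g$ determines $e$.

\begin{lemma}\label{lem:dir}
Given $\Theta$ and $g\in L^2$, there are functions $g_e$, $e\in\Theta$, such that $T_e(f,g-g_e)$ is negligible and $\sum_{e\in\Theta}\|g_e\|_2^2\lesssim\|g\|_2^2$.
\end{lemma}

\begin{proof}
If $\psi\sim\si$, there are $O(1)$ vectors $e\in\Theta$, and we take $g_e=g$. Suppose $\psi\ll\si$, so that $|w|\sim\si$. Let $\eta=b/\Phi$ and $\omega=a/|a|$. Since $|a|/\Phi=(1-|\eta|^2)^{1/2}\sim A$ and $w\cdot\omega=O(J/A)$, on the support we have
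\[
\eta\cdot\omega=(1-|\eta|^2)_+^{1/2}+O(J/A),\qquad |\eta\cdot\omega^\perp|\sim\si .
\]
Since $\si\psi=J/A$, these relations persist when $\omega$ is replaced by $e$. They also persist when $\eta$ is moved by $cJ$. Let $E_e$ be the set of all $\eta$ which satisfy them with $\omega=e$, and let $\widehat{g_e}=1_{\la E_e}\widehat g$. For fixed $\eta$ the two relations confine $e$ to at most two arcs of length $O(J/(A\si))=O(\psi)$. So the sets $E_e$ overlap boundedly.
\end{proof}

Let $g\in L^2$ and $|h|\le1$, with $h$ supported in a disc of radius $O(1)$. We define
\[
F_e(y)=\int T_e(\delta_y,g)(x)h(x)\,dx,\qquad m_e(y)=\int_{y+Z_e}|g_e|^2 ,
\]
where $Z_e=\{w:|w\cdot e|\le CJ/A,\ |w\cdot e^\perp|\le C\si\}$ with $C$ large. For an arc $I\subset\Theta$ we put $F_I=\sum_{e\in I}F_e$ and $m_I=\sum_{e\in I}m_e$. By a \emph{$\Theta$-box} we mean a rectangle with sides $\sim J$ along $e_\Theta$ and $\sim J/\si$ along $e_\Theta^\perp$. It is comparable to such a rectangle with axes $e,e^\perp$, for any $e\in\Theta$.

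\begin{lemma}\label{lem:loc}
Let $Y$ be a $\Theta$-box, $y\in Y$ and $e\in\Theta$. Then
\begin{align}
|F_e(y)|^2&\lea\la^{-2}A\si^{-1}m_e(y),\label{a}\\
MF_\Theta(y)&\lea\la^{-2}\si^2J^{-1}m_\Theta(y)\qquad\text{if }\si<c_0,\label{b}\\
\|F_e\|_{L^2(Y)}^2&\lea\la^{-3}J\si^{-2}m_e(y).\label{c}
\end{align}
For a piece of type I we also have
\begin{equation}\label{d}
\sum_{e\in\Theta}\|F_e\|_{L^2(Y)}\lea\la^{-1}(AJ)^{1/2}\si^{-1}\|g\|_{(1)} .
\end{equation}
\end{lemma}

\begin{proof}
We use the coordinates of \eqref{box}, with the origin in $Y$. For $y\in Y$, the variable $x$ is confined to a rectangle $X$ with sides $\sim A$ and $\sim J/\si$, and $z$ to a rectangle $Z$ with sides $\sim J/A$ and $\sim\si$. Attach the angular cutoff to the factor $\beta_A$ in \eqref{amp}. Then each of the four factors is adapted to $X\times Y\times Z$. By expanding in Fourier series, we may discard any of these factors when we estimate an operator norm. Keeping only $\varphi\,\beta_J$ and using Lemmas \ref{lem:L2} and \ref{lem:dir}, we obtain
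\begin{equation}\label{Ty}
\|T_e(\delta_y,g)\|_2^2\lea\la^{-2}J^{-1}m_e(y).
\end{equation}
Since $|X|\sim AJ/\si$, this gives \eqref{a}.

To prove \eqref{b}, we write $F_\Theta=\sum_\theta F^\theta$ by inserting a partition of unity in $a/|a|$ at the scale $\si^2$. For fixed $y$ this splits $x$ into boundedly overlapping sets of measure $O(\si^2)$. The supports of the functions $T_e(\delta_y,g)$ also overlap boundedly. Hence \eqref{Ty} gives
\[
\sum_\theta|F^\theta(y)|^2\lesssim\si^2\|T_\Theta(\delta_y,g)\|_2^2\lea\la^{-2}\si^2J^{-1}m_\Theta(y).
\]
By frequency localization, the spectra of the $F^\theta$ lie in boundedly overlapping discs of radius $C\rho^{-1}$. So $MF_\Theta\lesssim\sum_\theta MF^\theta$. The tail of the average $M$ beyond distance $J$ is negligible, and \eqref{b} follows after enlarging the constant in $Z_e$.

For \eqref{c} we keep only the factor $\varphi$. By duality it suffices to show
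\[
\|T(f,g)\|_{L^1(X)}\lesssim\la^{-3/2}J^{1/2}\si^{-1}\|f\|_2\|g\|_2
\]
for $g$ supported in $Z$. If $J\sim\si^2$, this is \eqref{22}. If $J\ll\si^2$, we may also assume $|z|\sim\si$ on the support of $g$. Consider the part where $|z_2|\sim\si$, so that $|x_2-z_2|\sim\si$. Plancherel's theorem, first in $x_1$ and then in $\tau$, shows that for fixed $x_2$
\[
\int_{\tau\sim\la}\int|S_\tau g|^2dx_1d\tau\lesssim\frac1\la\iint\Big|\int e^{i\tau(x_2-z_2)^2}g(z)\,dz_2\Big|^2dz_1d\tau\lesssim\frac{\|g\|_2^2}{\la\si}.
\]
We integrate over $|x_2|\lesssim J/\si$ and apply the Cauchy-Schwarz inequality in \eqref{schr}. This gives the desired bound. The remaining part, where $|z_1|\sim\si$, occurs only if $\si\sim1$ and $A\sim J$. Then both sides of $X$ are $\sim J$, and the same argument applies with the coordinates exchanged.

Finally we prove \eqref{d}. Let $f$ be supported in $Y$ with $\|f\|_2=1$, and put $G(z)=\int T_e(f,\delta_z)h\,dx$. We keep only $\varphi\,\beta_{\si^2}(b\cdot w)$ and use Lemma \ref{lem:L2} with $y$ and $z$ exchanged. This gives $\|T_e(f,\delta_z)\|_2\lea(\la\si)^{-1}$. We claim that
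\begin{equation}\label{MG}
MG\lea\la^{-2}\si^{-2}AJ .
\end{equation}
If $\si\ge c_0$, this follows from $|X|\sim AJ$. If $\si<c_0$, we repeat the proof of \eqref{b} with a partition of unity in $b/|b|$. For fixed $z$, each of the resulting sets of $x$ now has measure $O(J)$. This is clear if $J\sim\si^2$. If $J\ll\si^2$, the set lies in a strip of width $O(\si^2)$ which crosses $X$ at an angle $\sim\si$, and $X$ has width $\sim J/\si$. This proves \eqref{MG}.

By \eqref{MG} and the Cauchy-Schwarz inequality on each square $B$,
\[
\|F_e\|_{L^2(Y)}\lea\la^{-1}(AJ)^{1/2}\si^{-1}\sum_B\rho\|g\|_{L^2(B)},
\]
where $B$ runs over the squares which meet the $z$-support of the amplitude of $T_e$ for some $y\in Y$. Each $B$ occurs for $O(1)$ vectors $e\in\Theta$. Indeed, either $\psi\sim\si$, or $|z|\sim\si$ and $|z\cdot e|\lesssim\si\psi$ on $B$. Summation in $e$ gives \eqref{d}.
\end{proof}

We also need orthogonality in $e$. Let $S$ be a rectangle with sides $\gtrsim J$, and let $\chi_S$ be a bump function which equals $1$ on $S$ and is supported in and adapted to the double $2S$. By frequency localization, $\chi_SF_e$ has spectrum where $|\xi|\sim\la A$ and $\xi/|\xi|=-e+O(\psi)$. The smooth projections to these sets are almost orthogonal on $L^2$ and uniformly bounded on $L^\infty$. By interpolation, as in \cite{TVV}, for any arc $I\subset\Theta$,
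\begin{equation}\label{orth}
\|F_I\|_{L^s(S)}\lesssim\Big(\sum_{e\in I}\|F_e\|_{L^s(2S)}^{s'}\Big)^{1/s'},\qquad s=2,4 .
\end{equation}

\section{Proof of Proposition \ref{prop:43}}

We continue to work with a fixed piece \eqref{amp}. Set
\[
\CN_1(g)=\la^{-1}\|g\|_{(4/3)},\qquad \CN_2(g)=\la^{-5/4}\|g\|_2 .
\]

\begin{lemma}\label{lem:key}
Let $F_\Theta$ be formed from $(g,h)$, and $F_{\Theta'}$ from another such pair $(g',h')$. Then
\begin{equation}\label{key}
\int|F_\Theta F_{\Theta'}|^2\lea\vt(\Theta,\Theta')^{-1}\CN_j(g)^2\CN_j(g')^2
\end{equation}
holds for $j=2$. If the piece is of type I, it also holds for $j=1$.
\end{lemma}

Assuming the lemma for the moment, we prove Proposition \ref{prop:43}. We may suppose that $f$ and $g$ are supported in a disc of radius $O(\si)$. Take $j=1$ if $q=\frac43$ and $j=2$ otherwise. Omitting the arcs with $P_\Theta g=0$, we put
\[
n_\Theta=\CN_j(P_\Theta g),\qquad t_\Theta=\|T_\Theta(f,P_\Theta g)\|_1/n_\Theta .
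\]
We form $F_\Theta$ from the function $t_\Theta^{1/3}n_\Theta^{-1}P_\Theta g$, choosing $h$ (which depends on $\Theta$) so that $\int fF_\Theta=t_\Theta^{4/3}$. The function $\overline{F_\Theta}$ has spectrum in $R_\Theta$, up to a negligible error. So \eqref{cf}, \eqref{key} and \eqref{schur} give $\|\sum F_\Theta\|_4^4\lea\si^{-1}\sum t_\Theta^{4/3}$. Therefore
\[
\|t\|_{\ell^{4/3}}\lea\si^{-1/4}\|f\|_{4/3}.
\]
Each $T_\Theta(f,P_\Theta g)$ is supported in a set of measure $O(\si)$. Since $r\le1$, H\"older's inequality yields
\[
\Big\|\sum_\Theta T_\Theta(f,g)\Big\|_r\lesssim\si^{\frac1r-1}\Big(\sum_\Theta(t_\Theta n_\Theta)^r\Big)^{1/r}\lea\si^{\frac1q-\frac12}\|f\|_{4/3}\|n\|_{\ell^q}.
\]
For $q=\frac43$ we apply \eqref{restr} and obtain \eqref{V1}. For $q=2,4$, Plancherel's theorem and the support condition on $g$ give
\[
\|n\|_{\ell^q}\lesssim\la^{-5/4}\|g\|_2\lesssim\la^{-5/4}\si^{1-\frac2q}\|g\|_q,
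\]
and \eqref{V2} follows.

It remains to prove Lemma \ref{lem:key}. By the Cauchy-Schwarz inequality it suffices to show
\begin{equation}\label{diag}
\|F_\Theta\|_4^4\lea\si^{-1}\CN_j(g)^4
\end{equation}
and to prove \eqref{key} for $\vt(\Theta,\Theta')\gg\si$. In the latter case $\si<c_0$ and $A\sim1$. For each arc $\Theta$ we fix a tiling of $\R^2$ by $\Theta$-boxes $Y$, whose centers we denote by $y_Y$.

\begin{proof}[Proof of Lemma \ref{lem:key} for $j=2$]
Let $S$ be a translate of $Z_e$ or of $2Z_e$. Let $I'\subset\Theta'$ be an arc such that $\psi+|e-e'|\sim\vt$ for all $e'\in I'$. Here $\Theta'=\Theta$ is allowed. We claim that
\begin{equation}\label{mass}
\int_S|F_{I'}|^2\lea\frac{J}{\la^3\si^2A^2}\Big(1+\frac\si\vt\Big)\sum_{e'\in I'}\|g'_{e'}\|_2^2 .
\end{equation}
Indeed, fix $e'$ and $z$. The $\Theta'$-boxes $Y$ which meet $2S$ and satisfy $z\in y_Y+Z_{e'}$ lie in a rectangle with sides $O(J/A)$ and $O(J/(A\vt)+J/\si)$. So their number is $O(A^{-2}(1+\si/\vt))$. Now \eqref{mass} follows from \eqref{orth} with $s=2$, on summing \eqref{c} over the boxes which meet $2S$.

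To prove \eqref{diag} we use a Whitney decomposition
\[
F_\Theta^2=\sum_{\psi\lesssim\vt\lesssim\si}\ \sum_{(I,I')}F_IF_{I'} .
\]
Here $\vt$ is dyadic, $I$ and $I'$ are arcs of length $c\vt$ from a fixed grid, and $\psi+|e-e'|\sim\vt$ on $I\times I'$. For fixed $\vt$ the spectra of the products $F_IF_{I'}$ lie in boundedly overlapping sectors. By \eqref{a},
\[
|F_I(y)|^2\lea\frac\vt\psi\,\frac A{\la^2\si}\sum_{e\in I}\int1_{z-Z_e}(y)\,|g_e(z)|^2dz .
\]
We multiply by $|F_{I'}(y)|^2$, integrate in $y$ and use \eqref{mass} with $S=z-Z_e$. Since $\psi A\si=J$, we get
\[
\int|F_IF_{I'}|^2\lea\la^{-5}\si^{-1}\sum_{e\in I}\|g_e\|_2^2\sum_{e'\in I'}\|g_{e'}\|_2^2 .
\]
Summing over $(I,I')$ and $\vt$ and using Lemma \ref{lem:dir}, we obtain \eqref{diag}.

Now let $\vt(\Theta,\Theta')\gg\si$. We argue in the same way, using \eqref{b} in place of \eqref{a}. Since $\int_SMF_{\Theta'}\lesssim\int_{2S}|F_{\Theta'}|^2$ up to a negligible error, \eqref{mass} gives
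\[
\int MF_\Theta\,MF_{\Theta'}\lea\frac{\si^2}{\la^2J}\cdot\frac J{\la^3\si^2}\,\|g\|_2^2\|g'\|_2^2=\CN_2(g)^2\CN_2(g')^2 .
\]
By \eqref{bil} this proves \eqref{key}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:key} for $j=1$]
Only the values of $g$ on a disc of radius $O(1)$ matter. We sort the squares $B$ according to the dyadic size of $\|g\|_{L^2(B)}$. Apart from a remainder which is controlled by the trivial bound, there are $O(\log\la)$ classes. If $g$ lives on one class, then $\|g\|_2\|g\|_{(1)}\sim\|g\|_{(4/3)}^2$. So it suffices to prove the estimates with $\CN_1(g)^2$ replaced by
\[
Q(g)=\la^{-2}\|g\|_2\|g\|_{(1)},
\]
and likewise for $g'$.

Let $Y$ be a $\Theta$-box. By \eqref{orth} with $s=4$ and H\"older's inequality,
\[
\int_Y|F_\Theta|^4\lesssim\Big(\sum_{e\in\Theta}\|F_e\|_{L^\infty(2Y)}^2\Big)\Big(\sum_{e\in\Theta}\|F_e\|_{L^2(2Y)}\Big)^2 .
\]
Hence \eqref{a} and \eqref{d} give
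\begin{equation}\label{Y1}
\int_Y|F_\Theta|^4\lea\la^{-4}A^2J\si^{-3}\,m_\Theta(y_Y)\|g\|_{(1)}^2 .
\end{equation}
If $\si<c_0$, then \eqref{b} and \eqref{d} similarly give
\begin{equation}\label{Y2}
\int_Y(MF_\Theta)^2\lea\la^{-4}\,m_\Theta(y_Y)\|g\|_{(1)}^2 .
\end{equation}
A translate of $Z_e$ contains $O(\si^2/(AJ))$ of the centers $y_Y$. So, summing \eqref{Y1} over $Y$, we get $\|F_\Theta\|_4^4\lea A\si^{-1}Q(g)^2$. This proves \eqref{diag}.

Now let $\vt=\vt(\Theta,\Theta')\gg\si$ and $L=\si^2/\vt$. Let $\Omega$ be a set of diameter $O(L)$. Among the boxes which meet $\Omega$, only $O(1+L\si/J)$ have their centers in a given translate of $Z_e$. Thus \eqref{Y1} and \eqref{Y2} yield
\begin{equation}\label{Om}
\begin{aligned}
\int_\Omega|F_\Theta|^4&\lea\vt^{-1}Q(g)^2&&\text{if }L\ge J/\si,\\
\int_\Omega(MF_\Theta)^2&\lea Q(g)^2&&\text{if }L\le J/\si .
\end{aligned}
\end{equation}

Partition $\R^2$ into strips $V$ of width $\si^2$ perpendicular to $e_\Theta$. Let $g_V$ be the restriction of $g$ to the squares $B$ within distance $C\si^2$ of $V$. By \eqref{box} we have $|w\cdot e_\Theta|\lesssim\si^2$ on the support of the amplitude of $T_\Theta$. So replacing $g$ by $g_V$ does not change $F_\Theta$ on $V$, and changes $MF_\Theta$ there only negligibly. Also
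\[
\sum_VQ(g_V)\le\la^{-2}\|g\|_2\sum_V\|g_V\|_{(1)}\lesssim Q(g).
\]
Define $V'$ and $g'_{V'}$ in the same way from $\Theta'$. Each $\Omega=V\cap V'$ has diameter $O(L)$. We apply the Cauchy-Schwarz inequality on $\Omega$, use \eqref{Om} for $g_V$ and $g'_{V'}$, and sum over $V$ and $V'$. If $L\ge J/\si$, this gives
\[
\int|F_\Theta F_{\Theta'}|^2\lea\vt^{-1}Q(g)Q(g').
\]
If $L\le J/\si$, it gives $\int MF_\Theta\,MF_{\Theta'}\lea Q(g)Q(g')$, and the same bound follows from \eqref{bil}.
\end{proof}

\section{Proof of Proposition \ref{prop:nec}}

Let $\CB_\la$ be the operator with kernel \eqref{kernel}, and assume \eqref{pqr}. Testing on sums with independent random signs and using Khintchine's inequality, we obtain
\begin{equation}\label{MZ}
\Big\|\Big(\sum_{i,j}|\CB_\la(f_i,g_j)|^2\Big)^{\frac12}\Big\|_r\lesssim\Big\|\Big(\sum_i|f_i|^2\Big)^{\frac12}\Big\|_p\Big\|\Big(\sum_j|g_j|^2\Big)^{\frac12}\Big\|_q .
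\end{equation}
For $q=\infty$ we use this only when the supports of the $g_j$ overlap boundedly, in which case it remains valid.

Our test functions are nonnegative bumps multiplied by oscillating factors. Let $|x|\sim1$. Suppose that $\Phi\sim1$, and that the argument of $e^{i\la\Phi(x,y,z)}f_i(y)g_j(z)$ varies by at most a small constant, on the support of $f_i(y)g_j(z)$. Then
\begin{equation}\label{low}
|\CB_\la(f_i,g_j)(x)|\gtrsim\la^{\frac32-\alpha}\|f_i\|_1\|g_j\|_1 ,
\end{equation}
provided that the part of the kernel containing $e^{-i\la\Phi}$ contributes negligibly. This is so, by integration by parts in $z$, whenever $g_j$ below has an oscillating factor.

\emph{The condition $\alpha\ge\gamma(p)+\gamma(q)$.} Let $\delta=c\la^{-1/2}$ with $c$ small. To each exponent $s$ we associate a family of functions of $y\in\R^2$.
\begin{itemize}
\item[(i)] If $s\le\frac43$, we take a single bump on the disc $|y|\le c/\la$.
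\item[(ii)] If $\frac43<s\le2$, we take a bump on the disc $|y|\le\delta$, multiplied by $e^{i\la y\cdot e/\sqrt2}$. Here $e$ runs over a maximal $\delta$-separated set of unit vectors.
\item[(iii)] If $s>2$, we take a bump on the disc $|y-te^\perp|\le\delta$, multiplied by $e^{i\la y\cdot e/\sqrt2}$. Here $e$ runs over a maximal $\delta^{1/2}$-separated set of unit vectors, and $t\in\delta\mathbb Z\cap[\delta^{1/2},10\delta^{1/2}]$.
\end{itemize}
The discs in (iii) overlap boundedly and have total area $\sim\delta$. In all three cases, the $L^s$ norm of the square function of the family, divided by the $L^1$ norm of one member, is $\sim\la^{3/4-\gamma(s)}$.

Let $\{f_i\}$ and $\{g_j\}$ be the families associated with $p$ and $q$, and let $1\le|x|\le2$. If both are of the kind (i), the Bessel asymptotics give \eqref{low} on a set of $x$ of measure $\sim1$. Otherwise we choose $g_j$ as follows. In case (ii) we take $e=x/|x|+O(\delta)$. In case (iii) we take $e$ and $t$ with $x\cdot e>0$ and $x\cdot e^\perp=t+O(\delta)$. For $|y|\le\delta$ and $z\in\operatorname{supp}g_j$ we then have
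\[
\nabla_y\Phi=-\frac{x}{\sqrt2|x|}+O(\delta),\qquad\nabla_z\Phi=-\frac e{\sqrt2}+O(\delta).
\]
Since $\la\delta^2=c^2$, \eqref{low} holds for a suitable $f_i$. Thus \eqref{MZ} gives $\la^{3/2-\alpha}\lesssim\la^{3/2-\gamma(p)-\gamma(q)}$, and we let $\la\to\infty$.

\emph{The condition $\alpha\ge\frac5{3p}-1$.} Now let $\delta=c\la^{-1/3}$. For $x=|x|(\cos\theta,\sin\theta)$ in a small disc $\mathcal D$ about $(1,0)$, put
\[
z(x)=(2\cos2\theta)^{1/2}\,x^\perp .
\]
This map is a diffeomorphism onto its image. We have $x\cdot z(x)=0$ and $\Phi(x,0,z(x))=2x_1$. So, at $(x,0,z(x))$, the matrix $\Phi_{xz}$ is singular by \eqref{hess}, and $\partial_{y_1}\Phi=-\frac12$.

Let $\{x^k\}$ be a maximal $\delta$-separated subset of $\mathcal D$, and let $v^k$ be a unit vector with $\Phi_{xz}(x^k,0,z(x^k))v^k=0$. In the disc of radius $\delta$ about $z(x^k)$ we choose $\sim\delta^{-1}$ disjoint rectangles $Z_{k,l}$ of dimensions $\delta\times\delta^2$, with long side parallel to $v^k$. Let $g_{k,l}$ be a bump on $Z_{k,l}$ multiplied by $e^{-i\la\Phi(x^k,0,z)}$. The supports of these functions overlap boundedly. Let $f$ be a bump on the rectangle $|y_1|\le\delta^2$, $|y_2|\le\delta^3$, multiplied by $e^{i\la y_1/2}$.

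Suppose $|x-x^k|\le\delta$, $y\in\operatorname{supp}f$ and $z\in Z_{k,l}$. Since $\partial_{y_1}\Phi=-\frac12+O(\delta)$,
\[
\Phi(x,y,z)+\tfrac12y_1=\Phi(x,0,z)+O(\delta^3).
\]
Since $\Phi_{xz}v^k=O(\delta)$, the function $z\mapsto\Phi(x,0,z)-\Phi(x^k,0,z)$ varies by $O(\delta^3)$ on $Z_{k,l}$. As $\la\delta^3=c^3$, at each $x\in\mathcal D$ the bound \eqref{low} holds for $\gtrsim\delta^{-1}$ of the functions $g_{k,l}$. Hence \eqref{MZ} gives
\[
\la^{\frac32-\alpha}\cdot\delta^5\cdot\delta^3\cdot\delta^{-\frac12}\lesssim\delta^{\frac5p}.
\]
Letting $\la\to\infty$, we obtain $\alpha\ge\frac5{3p}-1$. \qed

\end{document}
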